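\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ln}{\mathcal{L}^n}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Rayleigh's conjecture]{Rayleigh's conjecture for clamped plates\\ in dimension five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P15, 49Q10, 35J40}
\keywords{Clamped plate, buckling load, polyharmonic operators, isoperimetric inequalities.}

\begin{document}

\begin{abstract}
We prove that the ball has the lowest fundamental tone among clamped plates of given volume in every dimension $n\geq5$. The ball is also optimal for the operator $(-\Delta)^k$ when $n\geq 2k+1$, and for the buckling load when $n\geq 8$. Nothing is assumed on the regularity of the domain or on the sign of the eigenfunctions.
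\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda(\Omega)$ be the lowest eigenvalue of an elliptic boundary value problem in an open set $\Omega\subset\Rn$. The isoperimetric problem for $\lambda$ asks for the solutions of
\begin{equation}\label{problem}
\min\big\{\lambda(\Omega):\Omega\subset\Rn\text{ open},\ \Ln(\Omega)=v\big\},
\end{equation}
where $v>0$ is fixed. For the Dirichlet Laplacian the solution is the ball, by the theorem of Faber and Krahn. The proof replaces an eigenfunction by the Schwarz rearrangement of its absolute value. Neither operation preserves the Sobolev space $H^2$, and much less is known for operators of higher order.

All functions on $\Rn$ will be real valued. For an integer $k\geq1$ and $u\in H^k(\Rn)$, we set
\[
E_k(u)=\int_{\Rn}|D^ku|^2dx,\qquad |D^ku|^2=\sum_{i_1,\dots,i_k=1}^n(\partial_{i_1}\cdots\partial_{i_k}u)^2 .
\]
For test functions we have $E_k(u)=\int u(-\Delta)^ku\,dx$, and in particular $E_2(u)=\int(\Delta u)^2dx$. Functions in $H^k_0(\Omega)$ are extended by zero. We consider \eqref{problem} for the two classical eigenvalues of a clamped plate.

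\medskip

1) \emph{Fundamental tone.} The lowest eigenvalue of $\Delta^2$ with the conditions $u=|\nabla u|=0$ on $\partial\Omega$ is
\[
\Gamma(\Omega)=\inf\Big\{\frac{E_2(u)}{\|u\|_2^2}:u\in H^2_0(\Omega),\ u\neq0\Big\}.
\]
In 1877, Rayleigh \cite{Ra} conjectured that the disk minimizes $\Gamma$ among plane domains of given area. The statement for balls in $\Rn$ also carries his name, see \cite[Chapter 11]{He}. Szeg\H{o} \cite{Sz} treated domains whose first eigenfunction has one sign, a property that fails in general. Building on work of Talenti \cite{Ta}, Nadirashvili \cite{Na} proved the conjecture for $n=2$, and Ashbaugh and Benguria \cite{AB} for $n=2,3$. For $n\geq4$ this method gives the inequality only up to a factor smaller than $1$, computed by Ashbaugh and Laugesen \cite{AL}. Leylekian \cite{Le1} found conditions under which a regular optimal domain is a ball.

\medskip

2) \emph{Buckling load.} The lowest eigenvalue of $\Delta^2u=-\Lambda\Delta u$, with the same boundary conditions, is
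\[
\Lambda(\Omega)=\inf\Big\{\frac{E_2(u)}{E_1(u)}:u\in H^2_0(\Omega),\ u\neq0\Big\}.
\]
P\'olya and Szeg\H{o} \cite{PS} conjectured in 1951 that the ball is again the minimizer. An inequality with a nonsharp constant can be found in \cite{AL}. An argument of Willms and Weinberger identifies an optimal domain with the ball under assumptions on its regularity and topology, see \cite{ABu}, \cite{He}, and \cite{SW}.

\medskip

In the next three theorems, $\Omega\subset\Rn$ is any nonempty open set of finite measure and $B$ is a ball with $\Ln(B)=\Ln(\Omega)$.

\begin{thm}\label{T1}
If $n\geq5$, then $\Gamma(\Omega)\geq\Gamma(B)$. If equality holds, then $\Omega$ is a ball up to a null set.
\end{thm}

\noindent Together with \cite{Na} and \cite{AB}, this proves Rayleigh's conjecture in every dimension $n\geq2$ except $n=4$. Our proof does not cover that case, see Remark \ref{four}.

Theorem \ref{T1} is the case $k=q=2$ of a result for operators of any order. Let
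\[
\lambda_{k,q}(\Omega)=\inf\Big\{\frac{E_k(u)}{\|u\|_q^2}:u\in H^k_0(\Omega),\ u\neq0\Big\}.
\]

\begin{thm}\label{T2}
Let $k\geq2$, $n\geq2k+1$, and $1\leq q<\frac{2n}{n-2k}$. Then $\lambda_{k,q}(\Omega)\geq\lambda_{k,q}(B)$. If equality holds, then $\Omega$ is a ball up to a null set.
\end{thm}

\noindent For $q=2$ this is the Faber--Krahn inequality for $(-\Delta)^k$. For the buckling load we need a larger dimension.

\begin{thm}\label{T3}
If $n\geq8$, then $\Lambda(\Omega)\geq\Lambda(B)$. If equality holds, then $\Omega$ is a ball up to a null set.
\end{thm}

\noindent We do not prove the P\'olya--Szeg\H{o} conjecture for $2\leq n\leq7$. We know of no earlier unconditional proof, in any dimension $n\geq2$, of this conjecture or of Theorem \ref{T2} with $k\geq3$.

The method also applies to the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|u\|_q\leq C\,E_k(u)^{\vartheta/2}\|u\|_2^{1-\vartheta},\qquad \vartheta=\frac nk\Big(\frac12-\frac1q\Big).
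\end{equation}

\begin{thm}\label{T4}
Let $k\geq2$, $n\geq2k+1$, and $2<q<\frac{2n}{n-2k}$. Any nonzero $u\in H^k(\Rn)$ attaining the best constant in \eqref{GN} is radial about some point.
\end{thm}

\noindent When $q$ is an even integer, this is due to Lenzmann and Sok \cite{LS}.

\medskip

One step of our proof draws on the work of Franceschi and Monti \cite{FM} on the isoperimetric problem in Grushin spaces. They minimize a dilation invariant quotient whose terms carry different powers of a single weight. Because of the gap between the exponents, a rearrangement adapted to one term strictly improves another, unless the competitor is already in the desired form. We use this principle in the radial variable, where it closes the gaps in the support of a radial function, much as in \cite[Theorem 3.2]{FM} and, earlier, in \cite{Mo}. A variation in the angular variables gives the spherical symmetry itself, which in that theorem is a hypothesis.

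The angular step can be described informally as follows. We apply the same M\"obius map, with conformal factor $\varrho$, to all spheres centered at one point. The volume and the $L^q$ integral acquire the weight $\varrho^{n-1}$, while the square of a derivative of angular order $j$ acquires, to leading order, the weight $\varrho^{n-1-2j}$. M\"obius maps modulo rotations form a hyperbolic space. On this space $\varrho^{n-1}$ is harmonic and $\varrho^\sigma$ is superharmonic for $0\leq\sigma\leq n-1$. This explains the condition $2k\leq n-1$.

Two ingredients of this step are classical. Summing second variations over the conformal fields of a sphere is the device of Lawson and Simons \cite{LaS} and Xin \cite{Xi}. Choosing the center so that first order terms vanish goes back to Szeg\H{o} and Weinberger, see \cite{We}. Frank and Lieb \cite{FL} combined such a centering with a summed second variation to identify optimizers. Geometric medians also appear in Kalaj's recent work \cite{Ka} on isoperimetric sets in rank one symmetric spaces.

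In Section \ref{S2}, we compute the summed second variation of $E_k$ exactly and determine its sign. Section \ref{S3} contains the radial rearrangements. In Section \ref{S4}, we obtain minimizers by concentration-compactness, in a class of functions that requires no regularity of the support; see \cite{ABu} and \cite{Le2} for related existence results. In Section \ref{S5}, we show that minimizers are radial and we deduce the four theorems.

\section{Representation and variation formulas}\label{S2}

Throughout this section, $k\geq1$ and $n>2k$.

\subsection{The energy on the cylinder}

Let $\Sp$ be the unit sphere of $\Rn$ and $\Cyl=\R\times\Sp$. To a function $u$ on $\Rn$ we associate the function $v=T_ku$ on $\Cyl$,
\[
v(t,\xi)=e^{(n/2-k)t}u(e^t\xi).
\]
Let $\HH_\ell$ be the space of spherical harmonics of degree $\ell$. We take the unitary Fourier transform of $v$ in $t$ and denote by $\widehat v_\ell(\tau)$ its projection onto $\HH_\ell$. The norm of $L^2(\Sp)$ is $\|\cdot\|$. We use the notation
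\[
\mu_\ell=\ell(\ell+n-2),\qquad \nu_\ell=\ell+\frac{n-2}2,\qquad z=\nu_\ell+\mathrm{i}\tau,
\]
so that $-\Delta_\Sp=\mu_\ell$ on $\HH_\ell$. Finally, we define the polynomials $P_0=1$ and
\[
P_k(z)=\prod_{j=0}^{k-1}(z+k-1-2j).
\]
They satisfy
\begin{equation}\label{shift}
P_k(z\pm1)=(z\pm k)P_{k-1}(z).
\end{equation}
The following representation by the Mellin transform is well known.

\begin{prop}\label{mellin}
A function $u\in L^2(\Rn)$ belongs to $H^k(\Rn)$ if and only if $v=T_ku\in H^k(\Cyl)$. In this case
\begin{equation}\label{rep}
E_k(u)=\sum_{\ell\geq0}\int_\R|P_k(z)|^2\,\|\widehat v_\ell(\tau)\|^2d\tau,
\end{equation}
and the right-hand side is comparable to $\|v\|^2_{H^k(\Cyl)}$. If $u\in H^k(\Rn)$ is radial, then
\begin{equation}\label{radial}
E_k(u)=\int_{\Rn}(G_ku)^2dx,\qquad\text{where } G_ku=r^k\Big(\frac1r\frac{d}{dr}\Big)^ku,\quad r=|x|.
\end{equation}
\end{prop}

\begin{proof}
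For $Y\in\HH_\ell$ and $a\in\mathbb C$ we have
\[
-\Delta(r^aY)=\big(\nu_\ell^2-(a+\nu_0)^2\big)r^{a-2}Y.
\]
Take $a=k-n/2+\mathrm i\tau$, so that $a+\nu_0=k-1+\mathrm i\tau$. The numbers $k-1-2j$, $0\leq j\leq k-1$, are symmetric about $0$. Therefore
\[
(-\Delta)^k(r^aY)=|P_k(z)|^2r^{a-2k}Y,\qquad G_kr^a=(-1)^kP_k(\nu_0-\mathrm i\tau)\,r^{a-k}.
\]
By Plancherel's theorem, \eqref{rep} and \eqref{radial} hold for $u\in C_c^\infty(\Rn\setminus\{0\})$.

Each factor of $P_k(z)$ has real part at least $\ell+n/2-k\geq\ell+1/2$. Hence $|P_k(z)|^2$ is comparable to $(1+\mu_\ell+\tau^2)^k$, and the two norms are equivalent. Since $n>2k$, the space $C_c^\infty(\Rn\setminus\{0\})$ is dense in $H^k(\Rn)$, and radial functions have radial approximations. The formulas thus extend to $H^k(\Rn)$.

Conversely, let $u\in L^2(\Rn)$ and $v\in H^k(\Cyl)$, and approximate $v$ by functions in $C_c^\infty(\Cyl)$. The corresponding functions on $\Rn$ form a Cauchy sequence for $E_k^{1/2}$. By the Sobolev inequality they converge in $L^{2n/(n-2k)}(\Rn)$, and the limit is $u$. So $D^ku\in L^2(\Rn)$ and $u\in H^k(\Rn)$.
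\end{proof}

\subsection{Conformal variations of concentric spheres}

For $i=1,\dots,n$, let $X_i(\xi)=\mathrm e_i-\xi_i\xi$ be the gradient on $\Sp$ of the coordinate $\xi_i$. We have
\begin{equation}\label{fields}
\mathrm{div}_\Sp X_i=-(n-1)\xi_i,\qquad X_i\xi_i=1-\xi_i^2,\qquad \sum_{i=1}^nX_i^2=\Delta_\Sp .
\end{equation}
Let $\phi_{i,s}:\Sp\to\Sp$, $s\in\R$, be the flow of $X_i$, and set
\[
u_{i,s}(r\xi)=u\big(r\phi_{i,s}(\xi)\big),\qquad r>0,\ \xi\in\Sp.
\]
By Proposition \ref{mellin}, $u\in H^k(\Rn)$ implies $u_{i,s}\in H^k(\Rn)$. For a functional $F$ we write
\[
\delta_iF(u)=\frac{d}{ds}F(u_{i,s})\Big|_{s=0},\qquad
\delta^2F(u)=\sum_{i=1}^n\frac{d^2}{ds^2}F(u_{i,s})\Big|_{s=0}.
\]
We say that $F$ has \emph{order zero} if $F(u)=\int_{\Rn}\Psi(u)\,dx$ for a Borel function $\Psi:\R\to[0,\infty)$. The examples we need are $\|u\|_q^q$ and
\[
V(u)=\Ln\big(\{u\neq0\}\big).
\]

\begin{prop}\label{zero}
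Let $F$ have order zero and $F(u)<\infty$. Then $s\mapsto F(u_{i,s})$ is smooth, and
\[
\delta_iF(u)=(n-1)\int_{\Rn}\Psi(u)\frac{x_i}{|x|}\,dx,\qquad \delta^2F(u)=0.
\]
\end{prop}

\begin{proof}
The Jacobian of $\phi_{i,s}$ is $J_{i,s}=\exp\int_0^s(\mathrm{div}_\Sp X_i)\circ\phi_{i,\sigma}\,d\sigma$, and
\[
F(u_{i,s})=\int_{\Rn}\Psi(u(x))\,J_{i,-s}(x/|x|)\,dx.
\]
By \eqref{fields}, the first two derivatives of $s\mapsto J_{i,-s}(\xi)$ at $s=0$ are
\[
(n-1)\xi_i\qquad\text{and}\qquad (n-1)^2\xi_i^2-(n-1)(1-\xi_i^2).
\]
The second expression has sum zero over $i=1,\dots,n$.
\end{proof}

\begin{prop}\label{second}
Let $u\in H^k(\Rn)$ and $v=T_ku$. Then $s\mapsto E_k(u_{i,s})$ is smooth, and
\begin{equation}\label{trace}
\delta^2E_k(u)=-2\sum_{\ell\geq1}\mu_\ell\int_\R W_k(z)\,\|\widehat v_\ell(\tau)\|^2d\tau,
\end{equation}
where
\[
W_k(z)=|P_k(z)|^2-\big(|z|^2-k(n-2-k)\big)|P_{k-1}(z)|^2 .
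\]
\end{prop}

\begin{proof}
We first reduce to smooth functions. In the coordinates $(t,\xi)$ we have $E_k(u)=\int_\Cyl|Lv|^2$, where $L$ is a vector valued differential operator of order $k$ with smooth coefficients independent of $t$. Changing variable by $\phi_{i,s}$, we get
\[
E_k(u_{i,s})=\int_\Cyl|L_{i,s}v|^2J_{i,-s}.
\]
Here $L_{i,s}$ has order $k$, and its coefficients are smooth in $(s,\xi)$ and independent of $t$. Only the coefficients depend on $s$. Hence the integral is smooth in $s$, and $\delta^2E_k(u)$ is a continuous quadratic form of $v\in H^k(\Cyl)$.

The right-hand side of \eqref{trace} is continuous as well. Indeed, $P_k(z)=z^k+O(|z|^{k-2})$ gives $W_k(z)=O(|z|^{2k-2})$, and $\mu_\ell\leq|z|^2$. We may thus assume that $v$ is a finite sum of products of a function in $C_c^\infty(\R)$ and a spherical harmonic. If $\mathcal E$ denotes the symmetric bilinear form associated with the right-hand side of \eqref{rep}, then by \eqref{fields}
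\begin{equation}\label{expand}
\delta^2E_k(u)=2\sum_{i=1}^n\mathcal E(X_iv,X_iv)+2\,\mathcal E(v,\Delta_\Sp v).
\end{equation}

Let $Y\in\HH_\ell$ with $\ell\geq1$, and let $p$ be its extension to a homogeneous harmonic polynomial. On $\Sp$ we have $X_iY=\partial_ip-\ell\xi_ip$. The polynomial $x_ip-|x|^2\partial_ip/(2\nu_\ell)$ is harmonic of degree $\ell+1$. Therefore
\[
X_iY=Y_i^++Y_i^-,\qquad Y_i^\pm\in\HH_{\ell\pm1},\qquad Y_i^-=\Big(1-\frac{\ell}{2\nu_\ell}\Big)\partial_ip .
\]
We have $\sum_i\|X_iY\|^2=\mu_\ell\|Y\|^2$ and $\sum_i\|\partial_ip\|^2=(\ell^2+\mu_\ell)\|Y\|^2=2\ell\nu_\ell\|Y\|^2$. Since $\mu_\ell=\ell(2\nu_\ell-\ell)$, it follows that
\begin{equation}\label{weights}
\sum_{i=1}^n\|Y_i^-\|^2=\mu_\ell\Big(1-\frac{\ell}{2\nu_\ell}\Big)\|Y\|^2,\qquad
\sum_{i=1}^n\|Y_i^+\|^2=\mu_\ell\frac{\ell}{2\nu_\ell}\|Y\|^2 .
\end{equation}
Harmonics of different degrees do not interact in \eqref{expand}. The only case to check is $Z\in\HH_{\ell+2}$, where
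\[
\sum_{i=1}^n\langle Y_i^+,Z_i^-\rangle=\sum_{i=1}^n\langle X_iY,X_iZ\rangle=\langle-\Delta_\Sp Y,Z\rangle=0 .
\]

We apply \eqref{weights} to $Y=\widehat v_\ell(\tau)$. By \eqref{rep}, the coefficient of $2\mu_\ell\|\widehat v_\ell(\tau)\|^2$ in \eqref{expand} is
\[
\frac{\ell}{2\nu_\ell}|P_k(z+1)|^2+\Big(1-\frac{\ell}{2\nu_\ell}\Big)|P_k(z-1)|^2-|P_k(z)|^2 .
\]
This equals $-W_k(z)$, by \eqref{shift} and the identity
\[
\frac{\ell}{2\nu_\ell}|z+k|^2+\Big(1-\frac{\ell}{2\nu_\ell}\Big)|z-k|^2=|z-k|^2+2k\ell=|z|^2-k(n-2-k).\qedhere
\]
\end{proof}

\subsection{Sign of the second variation}

Since $P_1(z)=z$ and $P_2(z)=z^2-1$, we have
\begin{equation}\label{W12}
W_1(z)=n-3,\qquad W_2(z)=2(n-5)|z|^2+4\tau^2+1 .
\end{equation}
So $W_2>0$ when $n\geq5$, which is all that Theorem \ref{T1} requires. The next proposition covers every order.

\begin{prop}\label{sign}
Let $k\geq2$ and $n\geq2k+1$. For any $u\in H^k(\Rn)$ we have $\delta^2E_k(u)\leq0$, with equality if and only if $u$ is radial about the origin.
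\end{prop}

\begin{proof}
By \eqref{trace}, it is enough to show that $W_k(z)>0$ when $\ell\geq1$. In this case $|z|\geq n/2>k$. Moreover, $n-2-k\geq k-1$. Letting $R=P_k/P_{k-1}$, it thus suffices to prove that
\begin{equation}\label{key}
|R(z)|^2>|z|^2-k(k-1)\qquad\text{for all $z\in\mathbb C$ with }|z|\geq k.
\end{equation}

The zeros $x_1,\dots,x_{k-1}$ of $P_{k-1}$ lie in $[-(k-2),k-2]$ and strictly interlace those of $P_k$. Hence $c_j=-P_k(x_j)/P_{k-1}'(x_j)>0$. As $R$ is odd, its partial fraction expansion is
\[
R(z)=z-\sum_{j=1}^{k-1}\frac{c_j}{z-x_j}=z-\sum_{j=1}^{k-1}\frac{c_jz}{z^2-x_j^2}.
\]
Let $x=|z|\geq k$. The second expression and the triangle inequality give $|R(z)|\geq R(x)$. Also, $R(x)>0$ because $x$ is larger than all the zeros of $P_k$ and $P_{k-1}$. The first expression shows that $R$ is strictly concave on $(k-2,\infty)$.

From \eqref{shift} and $P_k(x)=(x^2-(k-1)^2)P_{k-2}(x)$ we obtain
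\[
R(x)R(x\pm1)=(x\pm k)\big(x\mp(k-1)\big)=x^2\pm x-k(k-1).
\]
By strict concavity,
\[
R(x)^2>R(x)\,\frac{R(x+1)+R(x-1)}2=x^2-k(k-1),
\]
and \eqref{key} follows.
\end{proof}

\begin{rem}\label{four}
For $n=4$ we have $W_2(z)=2\tau^2-2\nu_\ell^2+1$, which changes sign for every $\ell\geq1$. So the argument above cannot be extended to the clamped plate in $\R^4$.
\end{rem}

\section{Radial rearrangements}\label{S3}

From now on, $k\geq2$ and $n\geq2k+1$. The class of admissible functions is
\[
\A_k=\big\{u\in H^k(\Rn):0<V(u)<\infty\big\}.
\]
We denote by $B_r$ the ball of radius $r$ centered at $0$, and we let $\omega_n=\Ln(B_1)$.

Let $u\in\A_k$ be radial. As a function of $r>0$, it is of class $C^{k-1}$ and $u^{(k-1)}$ is locally absolutely continuous. Consider the open set
\[
A=\big\{r>0:\big(u(r),u'(r),\dots,u^{(k-1)}(r)\big)\neq0\big\}.
\]
The derivatives of $u$ up to order $k$ vanish a.e.~on $\{u=0\}$. Hence $A$ agrees with $\{r>0:u(r)\neq0\}$ up to a null set, and its components are bounded intervals. We define $r_0>0$ and $\psi:A\to(0,r_0)$ by
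\[
\omega_nr_0^n=V(u),\qquad \frac1n\psi(r)^n=\int_{A\cap(0,r)}s^{n-1}ds .
\]
The map $\psi$ is injective, and for every Borel function $f\geq0$
\begin{equation}\label{push}
\int_Af(\psi(r))\,r^{n-1}dr=\int_0^{r_0}f(r)\,r^{n-1}dr .
\end{equation}
On each component of $A$, the function $r^n-\psi(r)^n$ is a nonnegative constant, which we call the \emph{gap} of the component. If all gaps vanish, then $\{u\neq0\}=B_{r_0}$ up to a null set.

In both theorems below we transport the top order derivative by $\psi$. The energy is then unchanged, while the denominator carries a negative power of $r$ and increases.

\subsection{Rearrangement for the fundamental tone}

\begin{thm}\label{rear1}
Let $u\in\A_k$ be radial and $1\leq q<\frac{2n}{n-2k}$. There is $u^*\in H^k_0(B_{r_0})$ such that $E_k(u^*)=E_k(u)$ and $\|u^*\|_q\geq\|u\|_q$. If the two norms are equal, then $\{u\neq0\}=B_{r_0}$ up to a null set.
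\end{thm}

\begin{proof}
For $0<r<s$, let
\[
K(r,s)=\frac{2^{1-k}}{(k-1)!}\,(s^2-r^2)^{k-1}s^{2-k-n}.
\]
Write $u(r)=f(r^2)$, so that $G_ku(r)=(2r)^kf^{(k)}(r^2)$. If $(a,b)$ is a component of $A$, then $f$ and its first $k-1$ derivatives vanish at $b^2$. Taylor's formula at $b^2$ gives
\begin{equation}\label{taylor}
u(r)=(-1)^k\int_r^bK(r,s)\,G_ku(s)\,s^{n-1}ds,\qquad a<r<b.
\end{equation}

Define $g$ a.e.~on $(0,r_0)$ by $g\circ\psi=|G_ku|$, and let
\[
u^*(r)=\int_r^{r_0}K(r,s)\,g(s)\,s^{n-1}ds,\qquad0<r<r_0 .
\]
To see that $u^*\in H^k_0(B_{r_0})$, approximate $g$ in $L^2(s^{n-1}ds)$ by functions $g_j\in C_c^\infty(0,r_0)$. The corresponding functions $u_j^*$ are polynomials in $r^2$ near $0$ and vanish near $r_0$, so they belong to $C_c^\infty(B_{r_0})$. They satisfy $G_ku_j^*=(-1)^kg_j$. By \eqref{radial} they form a Cauchy sequence in $H^k_0(B_{r_0})$, and they converge to $u^*$ at every $r\in(0,r_0)$. Thus $u^*\in H^k_0(B_{r_0})$, and $E_k(u^*)=E_k(u)$ by \eqref{radial} and \eqref{push}.

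Let $a<r<s<b$. We have $\psi(s)^n-\psi(r)^n=s^n-r^n$ and $\psi(s)\leq s$. The concavity of $t\mapsto t^{2/n}$ gives $\psi(s)^2-\psi(r)^2\geq s^2-r^2$. Therefore
\[
K(\psi(r),\psi(s))\geq K(r,s),
\]
with strict inequality if the gap of $(a,b)$ is positive. By \eqref{push} and \eqref{taylor},
\[
u^*(\psi(r))\geq\int_r^bK(\psi(r),\psi(s))\,|G_ku(s)|\,s^{n-1}ds\geq|u(r)| .
\]
If the gap is positive, the last inequality is strict wherever $u(r)\neq0$, that is, a.e.~in $(a,b)$. We conclude by raising to the power $q$ and integrating with \eqref{push}.
\end{proof}

\subsection{Rearrangement for the buckling load}

\begin{thm}\label{rear2}
Let $u\in\A_2$ be radial. There is $u^*\in H^2_0(B_{r_0})$ such that $E_2(u^*)=E_2(u)$ and $E_1(u^*)\geq E_1(u)$. If $E_1(u^*)=E_1(u)$, then $\{u\neq0\}=B_{r_0}$ up to a null set.
\end{thm}

\begin{proof}
Define $g$ a.e.~on $(0,r_0)$ by $g\circ\psi=\Delta u$. Let $u^*\in H^2(B_{r_0})\cap H^1_0(B_{r_0})$ be the solution of $\Delta u^*=g(|x|)$, which is radial. By the divergence theorem and \eqref{push}, for $r\in A$ we have
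\begin{equation}\label{flux}
\psi(r)^{n-1}(u^*)'(\psi(r))=\int_0^r\Delta u(s)\,s^{n-1}ds=r^{n-1}u'(r).
\end{equation}
The function $\Delta u$ is integrable on $\Rn$ and $u'$ vanishes at arbitrarily large radii, so $\Delta u$ has integral zero. Hence $(u^*)'(r_0)=0$ and $u^*\in H^2_0(B_{r_0})$. By \eqref{push} and \eqref{flux}, we have $E_2(u^*)=E_2(u)$ and
\[
E_1(u^*)=n\omega_n\int_A\Big(\frac{r}{\psi(r)}\Big)^{2n-2}u'(r)^2\,r^{n-1}dr\geq E_1(u).
\]
Since $u'$ does not vanish identically on any component of $A$, equality forces all gaps to be zero.
\end{proof}

\section{Existence of minimizers}\label{S4}

We treat the two problems together. Let
\[
N(u)=\int_{\Rn}|D^mu|^qdx,
\]
where either $m=0$ and $k,q$ are as in Theorem \ref{T2}, or $m=1$ and $k=q=2$. We set
\[
p=\frac{2n}{n-2(k-m)},\qquad\gamma=\frac2q-\frac2p>0,\qquad \I(u)=\frac{E_k(u)\,V(u)^\gamma}{N(u)^{2/q}} .
\]
The quotient $\I$ is invariant under translations, dilations, and multiplication by nonzero constants. Let $S$ be its infimum on $\A_k$. Since $D^mu=0$ a.e.~on $\{u=0\}$, the H\"older and Sobolev inequalities give
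\[
N(u)^{2/q}\leq V(u)^\gamma\|D^mu\|_p^2\leq C\,V(u)^\gamma E_k(u),
\]
and so $S>0$.

We use the following lemma of Lieb \cite{Li}. If $(f_j)$ is bounded in $H^1(\Rn)$ and $\inf_j\Ln(\{|f_j|>\varepsilon\})>0$ for some $\varepsilon>0$, then suitable translates of a subsequence converge weakly in $H^1(\Rn)$ to a nonzero function.

\begin{thm}\label{exist}
The quotient $\I$ attains its infimum on $\A_k$.
\end{thm}

\begin{proof}
Take $u_j\in\A_k$ with $N(u_j)=V(u_j)=1$ and $E_k(u_j)\to S$. By the Sobolev and H\"older inequalities, this sequence is bounded in $H^k(\Rn)$. The functions $f_j=|D^mu_j|$ are bounded in $H^1(\Rn)$ and in $L^p(\Rn)$, and
\[
1=\int_{\Rn} f_j^q\,dx\leq2^{-q}+\|f_j\|_p^q\,\Ln(\{f_j>1/2\})^{1-q/p}.
\]
So Lieb's lemma applies. After translating and passing to a subsequence, $u_j$ converges to a function $u\neq0$ weakly in $H^k(\Rn)$, strongly in $H^{k-1}_{\rm loc}\cap W^{m,q}_{\rm loc}$, and almost everywhere. By lower semicontinuity, the numbers
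\[
a=N(u),\qquad b=V(u),\qquad e=E_k(u)/S
\]
belong to $(0,1]$.

Choose $R_j\to\infty$ so slowly that the norms of $u_j-u$ in $H^{k-1}(B_{R_j+1})$ and in $W^{m,q}(B_{R_j+1})$ tend to $0$. Then the same norms of $u_j$ on the shell $B_{R_j+1}\setminus B_{R_j}$ tend to $0$. Let $0\leq\eta_j\leq1$ be smooth functions, equal to $0$ on $B_{R_j}$ and to $1$ outside $B_{R_j+1}$, with derivatives bounded uniformly in $j$. The functions $w_j=\eta_ju_j$ satisfy
\begin{gather*}
\lim_{j\to\infty}N(w_j)=1-a,\qquad \limsup_{j\to\infty}V(w_j)\leq1-b,\\
\limsup_{j\to\infty}E_k(w_j)\leq S(1-e).
\end{gather*}
The first relation follows from the choice of $R_j$. The second follows from Fatou's lemma on the sets $\{u_j\neq0\}\cap B_{R_j}$. For the third, note that $D^kw_j-\eta_jD^ku_j\to0$ in $L^2(\Rn)$ and $\liminf_j\int_{B_{R_j}}|D^ku_j|^2dx\geq E_k(u)$.

Let $\theta=1/(1+\gamma)$ and $\sigma=q(1+\gamma)/2=1+q(k-m)/n>1$. By the definition of $S$ and the arithmetic-geometric mean inequality, any $w\in\A_k\cup\{0\}$ satisfies
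\[
N(w)\leq\Big[\Big(\frac{E_k(w)}S\Big)^\theta V(w)^{1-\theta}\Big]^\sigma\leq\Big[\theta\,\frac{E_k(w)}S+(1-\theta)V(w)\Big]^\sigma .
\]
We apply this to $u$ and to $w_j$. With $c=\theta e+(1-\theta)b\in(0,1]$, we get
\[
a\leq c^\sigma,\qquad1-a\leq(1-c)^\sigma .
\]
As $\sigma>1$, the sum of these inequalities forces $c=1$. Then $a=b=e=1$ and $\I(u)=S$.
\end{proof}

\section{Shape of minimizers}\label{S5}

\subsection{Choice of the center}

\begin{prop}\label{center}
Let $F$ be a functional of order zero with $0<F(u)<\infty$. After a translation of $u$, we have $\delta_iF(u)=0$ for $i=1,\dots,n$.
\end{prop}

\begin{proof}
Consider the function
\[
M(y)=\int_{\Rn}\big(|x-y|-|x|\big)\Psi(u(x))\,dx,\qquad y\in\Rn .
\]
By dominated convergence, $M$ is of class $C^1$ and $M(y)/|y|\to F(u)>0$ as $|y|\to\infty$. So $M$ has a minimum point $y$, and there
\[
\int_{\Rn}\frac{x-y}{|x-y|}\Psi(u(x))\,dx=0.
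\]
We move $y$ to the origin and apply Proposition \ref{zero}.
\end{proof}

\subsection{Symmetry for the fundamental tone}

\begin{thm}\label{sym1}
Let $k\geq2$ and $n\geq2k+1$. Let $F_1,F_2$ be functionals of order zero and $a,b,c>0$. Assume that
\[
H(w)=E_k(w)-c\,F_1(w)^aF_2(w)^{-b}\geq0
\]
for all $w\in H^k(\Rn)$ with $F_1(w),F_2(w)\in(0,\infty)$. If $u$ is such a function and $H(u)=0$, then $u$ is radial about some point.
\end{thm}

\begin{proof}
The functional $H$ is translation invariant. By Proposition \ref{center}, we can assume that $\delta_iF_1(u)=0$ for all $i$. Each function $s\mapsto H(u_{i,s})$ is smooth and has a minimum at $s=0$. By Proposition \ref{zero} we have $\delta^2F_1(u)=\delta^2F_2(u)=0$, and the chain rule gives
\[
0\leq\delta^2H(u)=\delta^2E_k(u)-c\,b(b+1)F_1(u)^aF_2(u)^{-b-2}\sum_{i=1}^n\big(\delta_iF_2(u)\big)^2 .
\]
Hence $\delta^2E_k(u)\geq0$, and $u$ is radial by Proposition \ref{sign}.
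\end{proof}

With $F_1=N$, $F_2=V$, $a=2/q$, $b=\gamma$, and $c=S$, we find that in the case $m=0$ every minimizer of $\I$ is radial about some point.

With $F_1(w)=\|w\|_q^q$, $F_2(w)=\|w\|_2^2$, $a=2/(q\vartheta)$, $b=(1-\vartheta)/\vartheta$, and $c=C^{-2/\vartheta}$, where $C$ is the best constant in \eqref{GN}, we obtain Theorem \ref{T4}.

\subsection{Symmetry for the buckling load}

When $m=1$, the second variation of the denominator does not vanish and has the unfavorable sign. We control it by a second order isoperimetric inequality.

Let $j_\nu$ be the first positive zero of the Bessel function $J_\nu$. Freitas and Henrot \cite{FH} proved that, among bounded open sets $U\subset\Rn$ of given measure, the quantity
\[
\inf\Big\{\frac{E_1(w)}{\|w\|_2^2}:w\in H^1_0(U),\ w\neq0,\ \int_Uw\,dx=0\Big\}
\]
is smallest for two disjoint equal balls. In that case it equals the first Dirichlet eigenvalue of one of them. Consequently, for $w\in H^1(\Rn)$ with $V(w)\leq\omega_n$ and $\int w\,dx=0$ we have
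\begin{equation}\label{twisted}
E_1(w)\geq2^{2/n}j_{n/2-1}^2\,\|w\|_2^2 .
\end{equation}
To reduce \eqref{twisted} to bounded open sets, replace the positive and negative parts of $w$ by their Schwarz rearrangements, placed in disjoint balls.

We also need the inequality
\begin{equation}\label{bessel}
\frac{j_{n/2}^2}{j_{n/2-1}^2}\leq2^{2/n}\,\frac{2(n-5)}{n-3}\qquad\text{for }n\geq8 .
\end{equation}
The function $\nu\mapsto j_\nu$ is increasing and, by a theorem of Elbert \cite{El}, concave on $[0,\infty)$. Hence $j_{\nu+1}/j_\nu=1+(j_{\nu+1}-j_\nu)/j_\nu$ is decreasing. From the tabulated values $j_3=6.3801\ldots$ and $j_4=7.5883\ldots$, the left-hand side of \eqref{bessel} is at most $j_4^2/j_3^2<1.42$. The right-hand side is $\frac65\,2^{1/4}>1.42$ for $n=8$, it is $\frac43\,2^{2/9}>1.5$ for $n=9$, and it exceeds $\frac{10}7>1.42$ for $n\geq10$. This proves \eqref{bessel}.

\begin{thm}\label{sym2}
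Let $n\geq8$, $m=1$, and $k=q=2$. Any minimizer $u\in\A_2$ of $\I$ is radial about some point.
\end{thm}

\begin{proof}
After a dilation and a translation, we have $V(u)=\omega_n$ and $\delta_iV(u)=0$ for all $i$. Let $\lambda=E_2(u)/E_1(u)$. With $\kappa=j_{n/2}$, the function
\[
U=r^{1-n/2}J_{n/2-1}(\kappa r)-J_{n/2-1}(\kappa)
\]
belongs to $H^2_0(B_1)$ and solves $\Delta^2U=-\kappa^2\Delta U$. By the minimality of $u$, we have $\lambda\leq j_{n/2}^2$.

The functional $E_2-SE_1V^{-2/n}$ is nonnegative on $\A_2$ and vanishes at $u$. Since $\delta_iV(u)=\delta^2V(u)=0$, we get
\begin{equation}\label{stab}
\delta^2E_2(u)-\lambda\,\delta^2E_1(u)\geq0 .
\end{equation}

For $i<j$, consider the rotation field $L_{ij}=x_i\partial_j-x_j\partial_i$ and the function
\[
w_{ij}=|x|^{-1}L_{ij}u\in L^2(\Rn).
\]
On $\Sp$ the fields $L_{ij}$ are skew-adjoint, preserve each $\HH_\ell$, and satisfy $\sum_{i<j}L_{ij}^2=\Delta_\Sp$. Let $v=T_2u$. Then $T_1w_{ij}=L_{ij}v\in H^1(\Cyl)$. By Proposition \ref{mellin}, we have $w_{ij}\in H^1(\Rn)$ and
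\[
\sum_{i<j}E_1(w_{ij})=\sum_{\ell\geq1}\mu_\ell\int_\R|z|^2\|\widehat v_\ell(\tau)\|^2d\tau .
\]
Formulas \eqref{trace} and \eqref{W12} now give
\begin{align*}
-\tfrac12\delta^2E_2(u)&\geq2(n-5)\sum_{i<j}E_1(w_{ij})+\int_\Cyl|\nabla_\Sp v|^2,\\
-\tfrac12\delta^2E_1(u)&=(n-3)\int_\Cyl|\nabla_\Sp T_1u|^2=(n-3)\sum_{i<j}\|w_{ij}\|_2^2 .
\end{align*}

Each $w_{ij}$ vanishes a.e.~on $\{u=0\}$, so it is integrable and $V(w_{ij})\leq\omega_n$. It has mean zero on almost every sphere centered at the origin. Thus \eqref{twisted} applies to $w_{ij}$, and \eqref{stab} yields
\[
\int_\Cyl|\nabla_\Sp v|^2\leq\Big[(n-3)j_{n/2}^2-2(n-5)\,2^{2/n}j_{n/2-1}^2\Big]\sum_{i<j}\|w_{ij}\|_2^2 .
\]
The bracket is nonpositive by \eqref{bessel}. Hence $\nabla_\Sp v=0$ and $u$ is radial.
\end{proof}

\subsection{Optimal domains are balls}

We can now prove Theorems \ref{T1}--\ref{T3}. Let $\lambda$ stand for $\lambda_{k,q}$ when $m=0$, and for $\Lambda$ when $m=1$ and $n\geq8$. Any nonzero $u\in H^k_0(\Omega)$ belongs to $\A_k$ and satisfies $V(u)\leq\Ln(\Omega)$. Therefore
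\begin{equation}\label{lower}
\lambda(\Omega)\,\Ln(\Omega)^\gamma\geq S .
\end{equation}

Let $u$ be any minimizer of $\I$; there is one by Theorem \ref{exist}. By Theorem \ref{sym1} or Theorem \ref{sym2}, $u$ is radial after a translation. Let $u^*\in H^k_0(B_{r_0})$ be given by Theorem \ref{rear1} or Theorem \ref{rear2}, respectively. Then
\[
S\leq\lambda(B_{r_0})\,\Ln(B_{r_0})^\gamma\leq\frac{E_k(u^*)\,V(u)^\gamma}{N(u^*)^{2/q}}\leq\I(u)=S .
\]
By scaling, every ball gives equality in \eqref{lower}, and so $\lambda(\Omega)\geq\lambda(B)$. Moreover, $N(u^*)=N(u)$. By the equality case of the rearrangement theorems, the set $\{u\neq0\}$ is a ball up to a null set, for every minimizer $u$.

Finally, assume that $\lambda(\Omega)=\lambda(B)$. For $w\in H^k_0(\Omega)$, the H\"older and Sobolev inequalities give
\[
\int_{\Omega\setminus B_R}|D^mw|^qdx\leq C\,E_k(w)^{q/2}\,\Ln(\Omega\setminus B_R)^{1-q/p},
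\]
and the last factor tends to $0$ as $R\to\infty$. Together with Rellich's theorem, this shows that $N$ is sequentially weakly continuous on $H^k_0(\Omega)$. So $\lambda(\Omega)$ is attained by some $u\in H^k_0(\Omega)$, and
\[
S\leq\I(u)=\lambda(\Omega)V(u)^\gamma\leq\lambda(\Omega)\,\Ln(\Omega)^\gamma=S .
\]
Thus $u$ minimizes $\I$ and $V(u)=\Ln(\Omega)$. Up to null sets, $\Omega$ coincides with $\{u\neq0\}$, which is a ball. \qed

\end{document}
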